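\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}
\newcommand\xx{\mathbf{x}}
\newcommand\yy{\mathbf{y}}
\newcommand\zz{\mathbf{z}}
\newcommand\bb{\mathbf{b}}
\newcommand\cc{\mathbf{c}}
\newcommand\hh{\mathbf{h}}
\newcommand\uu{\mathbf{u}}
\newcommand\vv{\mathbf{v}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\zero{\mathbf{0}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\cB{\mathcal{B}}
\newcommand\intd{\,\mathrm{d}}
\newcommand\lle{\preccurlyeq}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{lemma}{section}

\title[Manin's conjecture]{Manin's conjecture for quadric bundles of bidegree $(1,2)$}
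\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and a power saving, for every smooth hypersurface of bidegree $(1,2)$ in $\PP^a\times\PP^b$ over $\QQ$ when $a,b\geq4$, and also when $a=3$ and $b\geq6$. The proof plays the two fibrations of the hypersurface against each other. Its main ingredient is an asymptotic formula for the zeros of an arbitrary non-singular quadratic form with large coefficients, whose error term does not involve the determinant.
\end{abstract}

\maketitle

\section{Introduction}
Let $V$ be a Fano variety over $\QQ$ with a dense set of rational points, and let $H$ be an anticanonical height. For $U\subset V$ put
$$N_U(B)=\#\{x\in U(\QQ):H(x)\leq B\}.$$
Manin's conjecture \cite{FMT89,BM90} predicts that, once accumulating subsets have been discarded,
$$N_U(B)\sim c_VB(\log B)^{\operatorname{rank}\Pic V-1}.$$
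Peyre \cite{Pey95} has proposed a value for $c_V$.

One of the few ways to attack this without a group action or a large number of variables is to fibre $V$ into conics or quadrics and add up the counts on the fibres. This is how de la Bret\`eche and Browning \cite{BB11} and Loughran \cite{Lou12} treated certain quartic del Pezzo surfaces. Two things are needed. One is a count on the fibres which remains valid far into the family. The other is the mean value of the resulting leading constants, which in \cite{Lou12} is a divisor problem. Both usually depend on the particular equation.

Here we obtain both, under no hypothesis on the equation other than smoothness, for the quadric bundles
$$V:\quad x_1Q_1(\yy)+\cdots+x_kQ_k(\yy)=0\qquad\text{in }\PP^{k-1}\times\PP^{n-1},$$
where $Q_1,\ldots,Q_k$ are integral quadratic forms in $n$ variables. Write $\bQ=(Q_1,\ldots,Q_k)$. Let $A_\xx$ be the Hessian matrix of $F_\xx=\xx\cdot\bQ$, and put $\Delta(\xx)=\det A_\xx$. Fix any norms on $\RR^k$ and $\RR^n$. Then
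$$H(x,y)=\|\xx\|^{k-1}\|\yy\|^{n-2}$$
is an anticanonical height, where $\xx$ and $\yy$ are primitive integer vectors representing $x$ and $y$.

\begin{theorem}\label{thm:main}
Suppose that $k,n\geq5$, or that $k=4$ and $n\geq7$. Assume that $V$ is smooth, and let $U$ be the open subset on which $\Delta(\xx)\neq0$ and $\bQ(\yy)\neq\zero$. There exist $c_V'\in\RR$ and $\delta>0$ such that
$$N_U(B)=c_VB\log B+c_V'B+O(B^{1-\delta}),$$
where $c_V>0$ is Peyre's constant.
\end{theorem}

Neither condition defining $U$ can be dropped in general. A rational zero of $\bQ$ contributes about $B^{k/(k-1)}$ points, and a quadric $F_\xx=0$ containing a rational hyperplane contributes about $B^{(n-1)/(n-2)}$. The constant $c_V$ is written out in Section \ref{sec:constant}.

As in the work of Browning and Heath-Brown \cite{BHB20}, we count $\yy$ on a quadric when $\xx$ is small and $\xx$ in a lattice when $\xx$ is large. Since the forms $Q_i$ are arbitrary, the family may contain quadrics which are very close to having low rank, over $\RR$ or over some $\QQ_p$. We therefore prove a result which treats all non-singular forms alike. It is stated as Theorem \ref{thm:quadric}. For example, if $n\geq7$ and $\theta<4/5$, it says that every non-singular integral form $F$ with coefficients at most $Y^\theta$ has
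$$c(F)Y^{n-2}\left(1+O(Y^{-\delta})\right)+O(Y^{n-2-\theta-\delta})$$
zeros of norm at most $Y$, where $c(F)$ is the Hardy--Littlewood constant. Other uniform versions of Heath-Brown's asymptotic formula \cite{HB96} are due to Browning and Hu \cite{BH19} and Kumaraswamy \cite{Kum24}. We remove the determinant by expressing the real and $p$-adic degeneracy of $F$ through the successive minima of a single lattice.

The ranges covered by the two fibrations overlap. Comparing them there gives the mean value of $c(F_\xx)$, so no singular series has to be averaged directly. A similar comparison occurs in the hyperbola method of Blomer and Br\"udern \cite{BB18}.

The closest earlier results concern small $k$ and $n$. The paper \cite{BHB20} proves the thin set form of the conjecture for $\sum x_iy_i^2=0$ with $k=n=4$, and Le Boudec \cite{LeB15} found the order of magnitude for this equation with $k=n=3$. Bonolis, Browning and Huang \cite{BBH22} treat a diagonal family with $(k,n)=(2,4)$, and Heath-Brown and Loughran \cite{HBL25} treat the Galois general case of $(k,n)=(2,3)$. For biprojective hypersurfaces in many variables see \cite{Sch16,BH19,Hu20,Hoc23}, and for upper bounds in small dimension see \cite{BV26}.

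Our ranges fail to overlap when $(k,n)=(4,5)$ or $(4,6)$, and we prove nothing in these cases. Nor do we settle the problem behind \cite{Lou12}, that of a general quartic del Pezzo surface, which has no conic bundle over $\QQ$.

Section two contains the count on a single quadric. Section three collects facts on the family, on lattices and on common divisors. Theorem \ref{thm:main} is deduced in Section four.

\textbf{Notation}: We write $e(t)=e^{2\pi it}$, $e_r(t)=e(t/r)$, and $|\cdot|$ for the Euclidean norm. Estimates involving $\varepsilon$ hold for every $\varepsilon>0$. The positive number $\delta$ may decrease from line to line. We often use that an affine variety of dimension $s$ and bounded degree has $O(Y^s)$ integer points in a cube of side $Y\geq1$. The same holds modulo a prime $p\gg Y$.

\subsection{The leading constant}\label{sec:constant}
The variety $V$ is rational, and $\Pic V=\Pic\overline V=\ZZ^2$ by the Lefschetz theorem. Both projections have fibres of positive dimension, so the two hyperplane classes span the effective cone. As $-K_V=\mathcal O(k-1,n-2)$, we find that $\alpha(V)^{-1}=(k-1)(n-2)$.

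The Tamagawa measure of a smooth biprojective hypersurface is computed from the Leray form in \cite[Sec.~3]{Sch16}. Its real factor is $(k-1)(n-2)\sigma_\infty/4$, where $\sigma_\infty$ is the Leray volume of the real solutions with $\|\xx\|,\|\yy\|\leq1$. Its factor at $p$, including the convergence factor $(1-1/p)^2$, is the Leray volume $\sigma_p$ of the solutions over $\ZZ_p$ with $\xx$ and $\yy$ primitive. For $\vv\in\RR^k\setminus\{\zero\}$ put
$$\phi(\vv)=|\vv|^{-1}\vol_{k-1}\{\xx\in\RR^k:\xx\cdot\vv=0,\ \|\xx\|\leq1\}.$$
This is continuous, and $\phi(\vv)\asymp|\vv|^{-1}$. Integrating first over $\xx$, we obtain
\begin{equation}\label{eq:peyre}
\begin{gathered}
c_V=\frac{\sigma_\infty}4\prod_p\sigma_p,\qquad
\sigma_\infty=\int_{\|\yy\|\leq1}\phi(\bQ(\yy))\intd\yy,\\
\sigma_p=(1-p^{1-k})\int_{\ZZ_p^n\setminus p\ZZ_p^n}\frac{\mathrm d\yy}{\max_i|Q_i(\yy)|_p}.
\end{gathered}
\end{equation}

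\section{A uniform counting problem for quadrics}
Let $n\geq5$ and let $F(\yy)=\frac12\yy^TA\yy$ be an integral quadratic form with $\Delta=\det A\neq0$. For $\cc\in\ZZ^n$ put
$$F^*(\cc)=\cc^T\adj(A)\cc,\qquad
S_r(\cc)=\sum_{\substack{a\bmod r\\(a,r)=1}}\ \sum_{\bb\bmod r}e_r(aF(\bb)+\bb\cdot\cc).$$
The singular series $\mathfrak S(F)=\sum_r r^{-n}S_r(\zero)$ converges absolutely, and it is non-negative because it is a product of local densities. Let $\nu_F$ be the Leray measure on the real cone $F=0$, and define
$$c(F)=\mathfrak S(F)\,\nu_F\{\|\yy\|\leq1\}\geq0.$$
Finally let $\theta_5=\theta_6=4/7$, and $\theta_n=4/5$ for $n\geq7$.

\begin{theorem}\label{thm:quadric}
Let $0<\theta<\theta_n$. There is a $\delta>0$ such that, if $Y\geq1$ and the coefficients of $F$ have modulus at most $Y^\theta$, then
$$\#\{\yy\in\ZZ^n:\|\yy\|\leq Y,\ F(\yy)=0\}
=c(F)Y^{n-2}\left(1+O(Y^{-\delta})\right)+O(Y^{n-2-\theta-\delta}).$$
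Both $\delta$ and the implied constants depend only on $n$, $\theta$ and the norm.
\end{theorem}

We may assume that $Y$ is large. Throughout this section
$$X=Y^\theta,\qquad R=YX^{1/2},$$
and $\eta>0$ is a small constant, on which implied constants may depend. We write $f\lle g$ for $f\ll Y^{O(\eta)}g$, where the constant in the exponent depends only on $n$.

\subsection{Some arithmetic estimates}

\begin{lemma}\label{lem:poly}
Let $G\in\ZZ[u_1,\ldots,u_N]$, with $N\leq n$, be a quadratic polynomial with coefficients of size at most $Y^{O(1)}$, whose quadratic part has rank at least $3$. Let $1\leq s\leq Y^{O(1)}$. Among the integer vectors with $|\uu|\ll s$, there are $O(Y^\varepsilon s^{N-2})$ at which $G$ vanishes and $O(Y^\varepsilon s^{N-1})$ at which $G$ is a square.
\end{lemma}
\begin{proof}
Splitting $\ZZ^N$ into cosets of a sublattice with a suitable bounded basis, we may assume that the leading principal minors of orders $1,2,3$ of the quadratic part are non-zero. Completing squares turns $G=0$ into
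$$a\ell_1^2+b\ell_2^2=G_1(u_3,\ldots,u_N),$$
where $ab\neq0$ and $G_1$ is a non-zero polynomial. The integers $\ell_1,\ell_2$ determine $u_1,u_2$ once the other variables are known. A non-zero value of $G_1$ has $O(Y^\varepsilon)$ representations of size $Y^{O(1)}$ by this binary form. Each of the $O(s^{N-3})$ zeros of $G_1$ gives $O(s)$ pairs $u_1,u_2$. This proves the first claim.

For the second, write $G=z^2$ as $a\ell_1^2+bz^2=G_2(u_2,\ldots,u_N)$ and argue in the same way.
\end{proof}

For $d\geq1$ consider the lattice
$$\Gamma_d=\{\cc\in\ZZ^n:2\cc\in A\ZZ^n+d\ZZ^n\}.$$
Since $\Delta\ZZ^n\subset A\ZZ^n$, we have $\Gamma_r=\Gamma_{(r,\Delta)}$.

\begin{lemma}\label{lem:gauss}
The sum $S_r(\cc)$ is multiplicative in $r$. It vanishes unless $\cc\in\Gamma_r$, and
\begin{equation}\label{eq:gauss}
S_r(\cc)\ll r^{n/2+1}(\det\Gamma_r)^{1/2}.
\end{equation}
Now let $(r,2\Delta)=1$ and $m=F^*(\cc)$. If $(r,m)=1$ then $|S_r(\cc)|\leq r^{(n+1)/2}$, and for $n=5$ we then have $S_r(\cc)=\mu^2(r)(\frac mr)r^3$. If $m=0$ and $n$ is odd, then $S_r(\cc)=0$ unless $r$ is a square.
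\end{lemma}
\begin{proof}
Multiplying $\cc$ by a unit modulo $r$ does not alter $S_r(\cc)$, so multiplicativity follows from the Chinese remainder theorem.

Let $\mathcal K$ be the kernel of $A$ modulo $r$. For fixed $a$, the square of the modulus of the sum over $\bb$ is
$$r^n\sum_{\hh\in\mathcal K}e_r(aF(\hh)+\hh\cdot\cc).$$
On $\mathcal K$ the function $e_r(aF(\hh))$ is a character of order at most two. The sum therefore vanishes unless $2\cc$ annihilates $\mathcal K$, that is, unless $\cc\in\Gamma_r$. Also $\#\mathcal K\leq2^n\det\Gamma_r$, which gives \eqref{eq:gauss}.

If $(r,2\Delta)=1$ we diagonalise $F$ modulo $r$ and find that
$$S_r(\cc)=\epsilon_r^nr^{n/2}\left(\frac{2^n\Delta}r\right)\sum_{(a,r)=1}\left(\frac ar\right)^ne_r(-\overline{2a\Delta}\,m),$$
where $\epsilon_r$ is $1$ or $i$ according as $r\equiv1$ or $3\pmod 4$. The last sum is a Gauss sum or a Ramanujan sum, and its standard evaluation gives the other claims.
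\end{proof}

We shall use the Weyl bound
\begin{equation}\label{eq:weyl}
L(\tfrac12+it,\chi)\ll(q(1+|t|))^{1/6+\varepsilon}
\end{equation}
for primitive characters $\chi$ modulo $q$. This is \cite[Thm.~1.1]{PY23}, which extends work of Conrey and Iwaniec \cite{CI00}.

\begin{lemma}\label{lem:rsum}
Let $d$ be a positive divisor of $\Delta$ and let $\rho\geq1$. Let $\psi$ be a smooth function supported on $[1/2,2]$ with $\psi,\psi',\psi''\ll1$. Then
$$\sum_{(r,\Delta)=d}\psi(r/\rho)r^{-n}S_r(\cc)\ll(\rho Y(1+|\cc|))^\varepsilon\rho^{1-n/2}(\det\Gamma_d)^{1/2}1_{\Gamma_d}(\cc)\,K,$$
where we may take
\begin{itemize}
\item[(a)] $K=(\rho/d)^{1/2}$, if $n$ is odd or $F^*(\cc)\neq0$;
\item[(b)] $K=\rho/d$, if $n$ is even and $F^*(\cc)=0$;
\item[(c)] $K=|F^*(\cc)|^{1/6}$, if $n=5$ and $F^*(\cc)$ is not a square.
\end{itemize}
In cases \textup{(a)} and \textup{(b)} the bound holds for the sum of the absolute values.
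\end{lemma}
\begin{proof}
Put $m=F^*(\cc)$. Let $D=2\Delta m$ if $m\neq0$, and $D=2\Delta$ otherwise. Write $r=r_1r_2$, where $r_1\mid D^\infty$ and $(r_2,D)=1$. There are $O((\rho|D|)^\varepsilon)$ choices for $r_1$. Each has $(r_1,\Delta)=d$, so that $r_1\geq d$ and $\Gamma_{r_1}=\Gamma_d$.

We bound $S_{r_1}$ by \eqref{eq:gauss}. With $M=\rho/r_1$, it then suffices to show that
$$\sum_{(r_2,D)=1}\psi(r_2/M)r_2^{-n}S_{r_2}(\cc)\ll(\rho|D|)^\varepsilon M^{1-n/2}K.$$
In cases (a) and (b) this is immediate from Lemma \ref{lem:gauss}, as $\Gamma_{r_2}=\ZZ^n$.

In case (c), the symbol $(\frac m\cdot)$ comes from a non-trivial primitive character $\chi$ of conductor at most $4|m|$. For $\re s\geq1/2+\varepsilon$, the series $\sum_{(r,D)=1}\mu^2(r)\chi(r)r^{-s}$ continues to $L(s,\chi)/\zeta(2s)$ times a finite Euler product of size $O(|D|^\varepsilon)$. The Mellin transform of $u^{-2}\psi(u)$ is $O(|s|^{-2})$ in vertical strips. Moving to the line $\re s=1/2+\varepsilon$ and using \eqref{eq:weyl}, we obtain the bound $M^{-3/2+\varepsilon}|m|^{1/6}|D|^{\varepsilon}$.
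\end{proof}

\subsection{Some oscillatory integrals}
Let $w$ be smooth with $0\leq w\leq1$, equal to $1$ for $\|\yy\|\leq1-Y^{-\eta}$ and to $0$ for $\|\yy\|\geq1+Y^{-\eta}$. Suppose that its derivatives of order $j$ are $O_j(Y^{j\eta})$. We study
$$N(w)=\sum_{F(\yy)=0}w(\yy/Y).$$
The delta method of Duke, Friedlander and Iwaniec \cite{DFI93}, in the form of \cite[Thms.~1, 2]{HB96}, gives
\begin{equation}\label{eq:delta}
N(w)=c_RR^{-2}Y^n\sum_{\cc\in\ZZ^n}\sum_{r\geq1}r^{-n}S_r(\cc)J_r(\cc),
\end{equation}
where $c_R=1+O(R^{-1})$ and
$$J_r(\cc)=\int_{\RR^n}w(\yy)h\left(\frac rR,\frac{F(\yy)}X\right)e\left(-\frac{Y\cc\cdot\yy}r\right)\intd\yy.$$
The smooth function $h(t,v)$ vanishes for $t>\max\{1,2|v|\}$. By \cite[Lemmas 5, 9]{HB96}, for $0<t\ll1$, any $N\geq0$ and any fixed $f\in C_c^\infty(\RR)$ we have
\begin{gather}
\partial_t^a\partial_v^bh(t,v)\ll_{a,b,N}t^{-1-a-b}\left(t^N+\min\{1,t/|v|\}^N\right),\label{eq:h1}\\
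\int f(v)h(t,v)\intd v=f(0)+O_{f,N}(t^N).\label{eq:h2}
\end{gather}

Fix $f_0\in C_c^\infty(\RR)$, independent of $F$, which equals $1$ at all values of $F/X$ on the support of $w$. Let $p_t$ be the Fourier transform of $f_0(v)h(t,v)$. Then
\begin{equation}\label{eq:J}
J_r(\cc)=\int_\RR p_{r/R}(z)I(z,Y\cc/r)\intd z,
\end{equation}
where
$$I(z,\uu)=\int w(\yy)e\left(zF(\yy)/X-\uu\cdot\yy\right)\intd\yy.$$
For all $t>0$ we have
\begin{equation}\label{eq:p}
p_t(z)\ll_N(1+t|z|)^{-N},\qquad p_t(z)-1\ll\min\{1,t(1+|z|)\}^n.
\end{equation}
The first estimate follows from \eqref{eq:h1} by integration by parts. For the second, expand $e(-zv)$ to order $n$. Apply \eqref{eq:h2} to the functions $v^jf_0(v)$ with $j<n$, and \eqref{eq:h1} to the remainder.

Let $\vv_1,\ldots,\vv_n$ be orthonormal eigenvectors of $A$, with eigenvalues $\alpha_i\ll X$. To powers of two $\rho,Z\geq1$ we attach the number and the box
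$$C=Y^{3\eta-1}\rho Z,\qquad
\cB=\left\{\cc\in\RR^n:|\cc\cdot\vv_i|\leq C\left(\frac1Z+\frac{|\alpha_i|}X\right)\text{ for all }i\right\}.$$

\begin{lemma}\label{lem:int}
If $1+|z|\asymp Z$ then
\begin{equation}\label{eq:I}
I(z,\uu)\lle(\rho/Y)^{n/2}(\vol\cB)^{-1/2}.
\end{equation}
If $\rho\ll R$, then for real $r\in[\rho/2,2\rho]$ and $j=0,1,2$ we have
$$(r\partial_r)^jJ_r(\cc)\lle(\rho/Y)^{n/2}\sum_{Z\ll Y^\eta R/\rho}\frac{Z\,1_\cB(\cc)}{(\vol\cB)^{1/2}}+O_N\left((Y(1+|\cc|))^{-N}\right).$$
\end{lemma}
\begin{proof}
Use the $\vv_i$ as coordinate axes and put $m_i=1+|z\alpha_i|/X$. Apply Parseval's identity in the coordinates with $m_i\geq2$. The Fourier transform of $e(\beta y^2/2)$ has modulus $|\beta|^{-1/2}$, and any partial Fourier transform of $w$ has $L^1$-norm $\lle1$. Hence $I(z,\uu)\lle\prod m_i^{-1/2}$, which is \eqref{eq:I}.

If $|\uu\cdot\vv_i|>Y^{2\eta}m_i$ for some $i$, then integration by parts in that coordinate gives $I(z,\uu)\ll_N|\uu\cdot\vv_i|^{-N}$. This applies to $\uu=Y\cc/r$ whenever $\cc\notin\cB$. Combining these bounds with \eqref{eq:p}, we see that the range $|z|>Y^\eta R/\rho$ is negligible in \eqref{eq:J}. A dyadic dissection of the remaining range proves the case $j=0$.

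Next, for $\uu=Y\cc/r$ we have $r\partial_re(-\uu\cdot\yy)=-(\yy\cdot\nabla)e(-\uu\cdot\yy)$. Integrate by parts and use $(\yy\cdot\nabla)F=2F$. This shows that $r\partial_rJ_r(\cc)$ is obtained from $J_r(\cc)$ by replacing $wh$ with
$$(nw+\yy\cdot\nabla w)h+w(t\partial_t+2v\partial_v)h.$$
For bounded $v$, the operators $t\partial_t$ and $v\partial_v$ preserve \eqref{eq:h1}, and hence the first bound in \eqref{eq:p}. The operator $\yy\cdot\nabla$ costs a factor $O(Y^\eta)$. The argument for $j=0$ therefore applies to $j=1,2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quadric}}
Given $\rho,Z$ and $d\mid\Delta$, let $\lambda_1\leq\cdots\leq\lambda_n$ be the successive minima of $\Gamma_d$ with respect to $\cB$. Put $T=\min\{X,dZ\}$. Then
\begin{equation}\label{eq:minima}
\frac1C\ll\lambda_1\leq\lambda_n\leq\frac TC,\qquad
\frac{\det\Gamma_d}{\vol\cB}\asymp\lambda_1\cdots\lambda_n,\qquad
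\frac\rho d\leq\frac{YC}T.
\end{equation}
Indeed, $\cB$ has diameter $O(C)$, which bounds $\lambda_1$. The columns of $A$ are independent vectors of $\Gamma_d$ in $(X/C)\cB$, and $d$ times the standard basis vectors are independent vectors of $\Gamma_d$ in $(dZ/C)\cB$. This bounds $\lambda_n$. The second relation is Minkowski's theorem, and the third follows from the definition of $C$.

We first treat the terms $\cc\neq\zero$ in \eqref{eq:delta}. Insert a smooth dyadic partition of unity in $r$, and sort by $d=(r,\Delta)$. Apply Lemma \ref{lem:rsum}, bounding the weight and its derivatives by Lemma \ref{lem:int}. There are $\lle1$ triples $(\rho,Z,d)$, and each has $C\lle X^{1/2}$. For a given triple, a set $\mathcal S$ of non-zero vectors for which $K$ is admissible in Lemma \ref{lem:rsum} contributes
\begin{equation}\label{eq:contribution}
\lle X^{-1}Y^{n/2-1}CKW,\qquad W=(\lambda_1\cdots\lambda_n)^{1/2}\,\#(\mathcal S\cap\Gamma_d\cap\cB).
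\end{equation}
When $n=5$ we have $F^*(\cc)\ll X^4C^2\lle X^5$ on $\cB$. By \eqref{eq:minima}, the three cases of Lemma \ref{lem:rsum} thus give
\begin{align}
&X^{-1}Y^{(n-1)/2}C^{3/2}T^{-1/2}W,\label{eq:a}\\
&X^{-1}Y^{n/2}C^2T^{-1}W,\label{eq:b}\\
&X^{-1/6}Y^{3/2}CW,\label{eq:c}
\end{align}
respectively. We may assume that $\lambda_1\leq1$, since otherwise $W=0$. Thus $1\ll C\lle X^{1/2}$. Put
\begin{align*}
E_1&=Y^{(n-1)/2}X^{(n-1)/4},&E_2&=Y^{(n-1)/2}X^{(n-4)/2},\\
E_3&=Y^{n/2}X^{(n-3)/4},&E_4&=Y^{n/2}X^{(n-5)/2}.
\end{align*}

Suppose first that exactly $j$ of the minima exceed $1$, where $1\leq j\leq n-1$. Then $T>C$, and
$$W\ll\prod_i(\lambda_i^{1/2}+\lambda_i^{-1/2})\ll C^{n/2-j}T^{j/2}.$$
So \eqref{eq:a} is
$$\ll Y^{(n-1)/2}C^{(n+3)/2-j}X^{(j-3)/2}\lle E_2,$$
as one checks at $C=1$ and $C=X^{1/2}$. Also \eqref{eq:b} is
$$\ll X^{-1}Y^{n/2}C^{n/2+2-j}T^{j/2-1}\lle E_3+E_4.$$
Here we used $T>C$ for $j=1$, and $T\leq X$ for $j\geq2$.

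Suppose next that $\lambda_n\leq1$, and put $s_i=1/\lambda_i$. Then $C\gg s_1\geq\cdots\geq s_n\geq1$. In a reduced basis, the points of $\Gamma_d\cap\cB$ have coordinates $u_i\ll s_i$, and $F^*$ becomes a non-singular form $G(\uu)$ with coefficients at most $Y^{O(1)}$. If $\mathcal S$ occupies a proportion $\varpi$ of this box of coordinates, then
$$W\ll\varpi(s_1\cdots s_n)^{1/2}.$$
In particular $W\ll C^{n/2}$, so \eqref{eq:a} is $\lle E_1$.

For \eqref{eq:b} we take $\mathcal S$ to be the set of zeros of $F^*$. The restriction of $G$ to the first $n-2$ variables is non-zero, so $\varpi\ll s_{n-2}^{-1}$. Its restriction to the first $n-1$ variables has rank at least $3$. Fixing $u_n$, cutting into cubes of side $s_{n-1}$ and applying Lemma \ref{lem:poly}, we get $\varpi\lle s_{n-1}^{-2}$. The geometric mean of these bounds gives $\varpi\lle(s_{n-2}s_{n-1}s_n)^{-1/2}$. Hence $W\lle C^{(n-3)/2}$, and \eqref{eq:b} is $\lle E_3$.

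For $n=5$ we improve on $E_1$. The $\cc$ for which $F^*(\cc)$ is a square, possibly zero, have $\varpi\lle s_5^{-1}$ by Lemma \ref{lem:poly}. For these $W\lle C^2$, and \eqref{eq:a} is $\lle Y^2X^{3/4}$. For the others we use \eqref{eq:c} with $W\ll C^{5/2}$. Thus $E_1$ may be replaced by
$$E_1'=Y^2X^{3/4}+Y^{3/2}X^{19/12}.$$

We turn to $\cc=\zero$. Replacing $p_{r/R}$ by $1$ in \eqref{eq:J}, for every $r\geq1$, produces the main term
$$c_RR^{-2}Y^n\mathfrak S(F)\int_\RR I(z,\zero)\intd z=c_RY^{n-2}\mathfrak S(F)\int w\intd\nu_F.$$
To bound the error, consider $r\asymp\rho$, $1+|z|\asymp Z$ and $(r,\Delta)=d$, where $\rho$ and $Z$ are now unrestricted. Put $P=\rho Z/R$, so that $C\geq PX^{1/2}$. By \eqref{eq:p}, \eqref{eq:I} and Lemma \ref{lem:rsum}, this range contributes $\lle\rho^\varepsilon\min\{1,P\}^n$ times \eqref{eq:a} if $n$ is odd, or times \eqref{eq:b} if $n$ is even. In both we now have
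$$W=(\lambda_1\cdots\lambda_n)^{1/2}\leq(T/C)^{n/2}.$$
The two expressions are therefore at most
$$Y^{(n-1)/2}X^{(n-3)/4}P^{(3-n)/2}\quad\text{and}\quad Y^{n/2}X^{(n-4)/4}P^{2-n/2},$$
respectively. In each case the exponent of $P$ lies in $(-n,-1]$. The sum over $\rho,Z,d$ is thus $\lle E_2$ for odd $n$, and $\lle E_3$ for even $n$.

Altogether
$$N(w)-c_RY^{n-2}\mathfrak S(F)\int w\intd\nu_F\lle
\begin{cases}E_1'+E_2,&n=5,\\E_1+E_2,&n\geq7\text{ odd},\\E_1+E_2+E_3+E_4,&n\text{ even}.\end{cases}$$
The terms $E_1,E_2,E_3,E_4,E_1'$ are smaller than $Y^{n-2-\theta}$ by a power of $Y$ provided that $\theta$ is less than
$$\frac{2(n-3)}{n+3},\quad\frac{n-3}{n-2},\quad\frac{2(n-4)}{n+1},\quad\frac{n-4}{n-3},\quad\min\left\{\frac47,\frac{18}{31}\right\},$$
respectively. For each $n$, those of these numbers that we need are at least $\theta_n$. So for small $\eta$ the error is $O(Y^{n-2-\theta-\delta})$.

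Finally, $\nu_F$ is a positive measure which is homogeneous of degree $n-2$. Hence
$$\mathfrak S(F)\int w\intd\nu_F=c(F)\left(1+O(Y^{-\eta})\right).$$
We may choose $w$ to lie either above or below the characteristic function of the unit ball, and the theorem follows. \qed

\section{Useful results}
From now on $V$ is as in Theorem \ref{thm:main}, and implied constants may depend on $\bQ$ and the norms. Put
$$\theta_0=\max\left\{\frac12,\frac2{k-1}\right\}.$$
Our assumptions on $k$ and $n$ ensure that $\theta_0<\theta_n$. When $\bQ(\yy)\neq\zero$, we write $g(\yy)$ for the greatest common divisor of the $Q_i(\yy)$.

\subsection{Singular fibres}

\begin{lemma}\label{lem:geometry}
The Jacobian matrix of $\bQ$ has rank $k$ at every non-zero point of the cone $\bQ(\yy)=\zero$. This cone is $\{\zero\}$ if $k\geq n$, and has dimension $n-k$ otherwise. For $1\leq j\leq n$, the non-zero $\xx\in\CC^k$ for which $A_\xx$ has corank at least $j$ form a set of dimension at most $k-j$.
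\end{lemma}
\begin{proof}
Smoothness of $V$ means that $\bQ(\yy)=\zero$ and $A_\xx\yy=\zero$ have no solution with $\xx,\yy\neq\zero$. This is the first claim, and the second follows from it.

For the third, let $\Sigma\subset\CC^k\setminus\{\zero\}$ be smooth and locally closed of dimension $s$, and suppose that $A_\xx$ has constant corank $j$ on $\Sigma$. Take $\xx\in\Sigma$, a tangent vector $\xx'$ there, and $\yy\in\ker A_\xx$. Extend $\yy$ to a local section of the kernel bundle and differentiate $A_\xx\yy=\zero$. Multiplying by $\yy^T$ gives $F_{\xx'}(\yy)=0$. So the restrictions of the $Q_i$ to $\ker A_\xx$ span a space of dimension at most $k-s$. They have no non-trivial common zero, whence $k-s\geq j$.
\end{proof}

In particular, $\Delta$ is not the zero polynomial.

\begin{lemma}\label{lem:singular}
Let $X=Y^{\theta_0}\geq1$. There are $O(X^{k-1}Y^{n-2+\varepsilon})$ integer solutions of $F_\xx(\yy)=\Delta(\xx)=0$ with $\|\xx\|\leq X$ and $\|\yy\|\leq Y$.
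\end{lemma}
\begin{proof}
The vector $\xx=\zero$ contributes $O(Y^n)$. By Lemma \ref{lem:geometry}, the other $\xx$ with $A_\xx=0$ contribute $O(X^{k-n}Y^n)$, and those for which $A_\xx$ has rank one or two contribute $O(X^{k-n+2}Y^{n-1})$. These are acceptable because $X^{k-1}\geq Y^2$, $X^{n-1}\geq Y^2$ and $X^{n-3}\geq Y$. Each of the remaining $O(X^{k-1})$ zeros of $\Delta$ contributes $O(Y^{n-2+\varepsilon})$, by Lemma \ref{lem:poly}.
\end{proof}

\subsection{Lattice point counting}
Let $\yy\in\ZZ^n$ with $\bQ(\yy)\neq\zero$. The lattice $\Lambda_\yy=\{\xx\in\ZZ^k:\xx\cdot\bQ(\yy)=0\}$ has rank $k-1$ and determinant $|\bQ(\yy)|/g(\yy)$. Call $\yy$ \emph{exceptional} if $\Delta$ vanishes on all of $\Lambda_\yy$. Put $b(\yy)=0$ if $\yy$ is exceptional or $\bQ(\yy)=\zero$, and otherwise
$$b(\yy)=g(\yy)\phi(\bQ(\yy)).$$
Note that $b(d\yy)=b(\yy)$ for $d\geq1$. Let $L_\yy(X)$ be the number of $\xx\in\Lambda_\yy$ with $\|\xx\|\leq X$.

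\begin{lemma}\label{lem:lattice}
If $\bQ(\yy)\neq\zero$ and $X\geq X_0>0$, then
$$\#\{\xx\in\Lambda_\yy:\|\xx\|\leq X,\ \Delta(\xx)\neq0\}=b(\yy)X^{k-1}+O\left((X/X_0)^{k-2}L_\yy(X_0)\right).$$
There are $O(Y^{n-3})$ exceptional vectors with $\|\yy\|\leq Y$.
\end{lemma}
\begin{proof}
The formula is trivial for exceptional $\yy$. Otherwise let $\mu_1\leq\cdots\leq\mu_{k-1}$ be the successive minima of $\Lambda_\yy$, and put
$$E(X)=\prod_{i\leq k-2}(1+X/\mu_i).$$
In a reduced basis, the ball $\|\xx\|\leq X$ becomes a convex body of volume $b(\yy)X^{k-1}$ inside a box with sides $O(X/\mu_i)$. Its boundary meets $O(E(X))$ unit cubes. The polynomial $\Delta$ is non-zero in these coordinates, so it has $O(E(X))$ integer zeros in the box. It remains to note that
$$E(X)\leq(X/X_0)^{k-2}E(X_0)\ll(X/X_0)^{k-2}L_\yy(X_0).$$

If $\yy$ is exceptional, then the linear form $\xx\cdot\bQ(\yy)$ divides $\Delta(\xx)$. So $\bQ(\yy)$ lies on one of at most $n$ fixed lines through the origin. The preimage of such a line is a cone, and one further quadratic equation cuts it down to $\bQ(\yy)=\zero$. By Lemma \ref{lem:geometry} it has dimension at most $n-3$.
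\end{proof}

\subsection{Common divisors}
We need to know that $b(\yy)$ is rarely large. We use Ekedahl's sieve in Bhargava's quantitative form \cite[Thm.~3.3]{Bha14}. For a fixed closed subscheme of $\mathbb A^n_\ZZ$ of codimension $k\geq2$, this says that $O(Y^nM^{1-k}+Y^{n-k+1})$ integer vectors of norm at most $Y$ reduce into the subscheme modulo some prime $p>M\geq2$.

\begin{lemma}\label{lem:gcd}
Let $K\geq1$. There are $O(Y^nK^{-10/9})$ primitive $\yy\in\ZZ^n$ with
$$Y/2<\|\yy\|\leq Y,\qquad 0<|\bQ(\yy)|\leq g(\yy)Y^2/K.$$
\end{lemma}
\begin{proof}
We may assume that $K\leq Y^2$ and that $Y$ is large. If $k\geq n$ then $g(\yy)\ll1$ and $|\bQ(\yy)|\gg Y^2$, by Lemma \ref{lem:geometry} and the Nullstellensatz, so the claim is trivial.

Let $k<n$. By Lemma \ref{lem:geometry} and Hensel's lemma, $\bQ$ has $O(d^{n-k+\varepsilon})$ primitive zeros modulo $d$. Similarly, the real $\yy$ with $|\yy|\asymp1$ and $|\bQ(\yy)|\leq\lambda$ have volume $O(\lambda^k)$.

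Suppose that $g(\yy)=d\leq Y^{3/4}$, and put $K'=\min\{K,Y\}\geq K^{1/2}$. On a cube of side $d$ meeting our region we have $|\bQ(\yy)|\ll dY^2/K'$. These values of $d$ therefore contribute
$$\ll Y^n\sum_{d}d^{-k+\varepsilon}\min\{1,d/K'\}^k\ll Y^nK'^{\,1-k+\varepsilon}\ll Y^nK^{-4/3}.$$

It now suffices to show that $g(\yy)>Y^{3/4}$ for only $O(Y^{n-9/4+\varepsilon})$ primitive vectors. Ekedahl's sieve gives this when $g(\yy)$ has a prime factor exceeding $Y^{3/4}$. Otherwise $g(\yy)$ has a divisor $d=d'p>Y^{3/4}$, with $p$ prime and $d',p\leq Y^{3/4}$. The values $d\leq Y$ contribute
$$\ll\sum_{d>Y^{3/4}}Y^nd^{-k+\varepsilon}\ll Y^{n-9/4+\varepsilon}.$$

If $d>Y$ then $p>Y^{1/4}$, so the first two claims of Lemma \ref{lem:geometry} hold modulo $p$. Write $\yy=\yy_0+d'\zz$, where $\yy_0$ is a primitive zero of $\bQ$ modulo $d'$. Then $\zz$ lies in a cube of side $O(Y/d')=O(p)$. Modulo $p$ it lies on a variety of codimension $k$ and bounded degree. This is a translate of the cone $\bQ=\zero$ if $p\nmid d'$, and of its tangent space at $\yy_0$ if $p\mid d'$. There are thus $O((Y/d')^{n-k})$ choices for $\zz$. Each $d$ contributes $O(Y^{n-k+\varepsilon})$, and the sum over $d\leq Y^{3/2}$ is $O(Y^{n-5/2+\varepsilon})$.
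\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\subsection{The two fibrations}
By a \emph{solution} we mean a pair $(\xx,\yy)\in\ZZ^k\times\ZZ^n$, not necessarily primitive, with
$$F_\xx(\yy)=0,\qquad\Delta(\xx)\neq0,\qquad\bQ(\yy)\neq\zero.$$
Put $a(\xx)=c(F_\xx)$ if $\Delta(\xx)\neq0$, and $a(\xx)=0$ otherwise. Define
$$\Phi(X)=X^{1-k}\sum_{\|\xx\|\leq X}a(\xx),\qquad\Psi(Y)=Y^{2-n}\sum_{\|\yy\|\leq Y}b(\yy).$$
By Lemma \ref{lem:gcd}, the sum of $b(\yy)$ over primitive vectors with $Y/2<\|\yy\|\leq Y$ is $O(Y^{n-2})$. Summing over dyadic shells and over multiples, we see that $\Psi$ is bounded.

Fix $\theta$ with $\theta_0<\theta<\theta_n$. We apply Theorem \ref{thm:quadric} with a slightly larger exponent, and note that $\bQ$ has $O(Y^{n-4})$ zeros of norm at most $Y$. For large $Y$ and any $\xx$ with $\|\xx\|\leq Y^\theta$, the number of solutions $(\xx,\yy)$ with $\|\yy\|\leq Y$ is then
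\begin{equation}\label{eq:fibre}
a(\xx)Y^{n-2}\left(1+O(Y^{-\delta})\right)+O(Y^{n-2-\theta-\delta}).
\end{equation}
Take $X_0=Y^{\theta_0}$. Summing \eqref{eq:fibre} over $\|\xx\|\leq X_0$ and adding the bound of Lemma \ref{lem:singular}, we obtain
\begin{equation}\label{eq:upper}
\sum_{\substack{\|\yy\|\leq Y\\\bQ(\yy)\neq\zero}}L_\yy(X_0)\ll X_0^{k-1}Y^{n-2+\varepsilon}(1+\Phi(X_0)).
\end{equation}
This is trivially true for bounded $Y$ as well.

\subsection{Summing over the fibres}

\begin{lemma}\label{lem:means}
There is a constant $\gamma$ such that, for $X,Y\geq1$,
$$\Phi(X)=\gamma+O(X^{-\delta}),\qquad\Psi(Y)=\gamma+O(Y^{-\delta}).$$
\end{lemma}
\begin{proof}
Let $Y$ be large and $(Y/2)^\theta\leq X\leq Y^\theta$. We count the solutions with $\|\xx\|\leq X$ and $\|\yy\|\leq Y$ in two ways. The first uses \eqref{eq:fibre}. The second uses Lemma \ref{lem:lattice} and \eqref{eq:upper}, with $X_0=Y^{\theta_0}$. After dividing by $X^{k-1}Y^{n-2}$, and using $X_0/X\ll Y^{\theta_0-\theta}$, we find that
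\begin{equation}\label{eq:compare}
\Phi(X)\left(1+O(Y^{-\delta})\right)=\Psi(Y)+O\left(Y^{-\delta}(1+\Phi(X_0))\right).
\end{equation}
Since $\Psi$ is bounded, this gives $\Phi(X)\leq O(1)+\frac12\sup_{1\leq X'\leq X}\Phi(X')$ for all large $X$. As $\Phi$ is locally bounded, it is bounded on $[1,\infty)$.

Now \eqref{eq:compare} reads $\Phi(X)=\Psi(Y)+O(Y^{-\delta})$. For $Y\leq Y'\leq2Y$ we may compare both $\Psi(Y)$ and $\Psi(Y')$ with $\Phi(Y^\theta)$, so that $\Psi(Y')-\Psi(Y)\ll Y^{-\delta}$. Summing over dyadic intervals proves the claim for $\Psi$, and the claim for $\Phi$ follows.
\end{proof}

\subsection{The hyperbola method}
Let $M(B)$ be the number of solutions with $\|\xx\|^{k-1}\|\yy\|^{n-2}\leq B$. For large $B$, define $X_1$ and $Y_1$ by
$$X_1=Y_1^\theta,\qquad X_1^{k-1}Y_1^{n-2}=B.$$
Then $M(B)=M_1+M_2-M_3$, where $M_1$ counts those with $\|\xx\|\leq X_1$, $M_2$ those with $\|\yy\|\leq Y_1$, and $M_3$ those with both properties.

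For $M_1$ we use \eqref{eq:fibre} with $Y^{n-2}=B\|\xx\|^{1-k}$, so that $Y\geq Y_1$. Lemma \ref{lem:means} and partial summation give
\begin{align*}
M_1&=B\sum_{0<\|\xx\|\leq X_1}\frac{a(\xx)(1+O(Y_1^{-\delta}))+O(Y_1^{-\theta-\delta})}{\|\xx\|^{k-1}}\\
&=\gamma(k-1)B\log X_1+c_1B+O(B^{1-\delta}),
\end{align*}
for a constant $c_1$. In the same way $M_3=\gamma B+O(B^{1-\delta})$.

For $M_2$ we use Lemma \ref{lem:lattice} with $X^{k-1}=B\|\yy\|^{2-n}$, so that $X\geq X_1$. On the shell $Y/2<\|\yy\|\leq Y$, where $Y=2^{-i}Y_1\gg1$, we take $X_0=Y^{\theta_0}$. By \eqref{eq:upper}, the error terms on this shell add up to
$$\ll BY^\varepsilon X_0/X_1\ll BY_1^{\theta_0-\theta+\varepsilon}.$$
There are $O(\log B)$ shells. Hence, for a constant $c_2$,
$$M_2=B\sum_{0<\|\yy\|\leq Y_1}\frac{b(\yy)}{\|\yy\|^{n-2}}+O(B^{1-\delta})
=\gamma(n-2)B\log Y_1+c_2B+O(B^{1-\delta}).$$

We conclude that
$$M(B)=\gamma B\log B+(c_1+c_2-\gamma)B+O(B^{1-\delta}).$$
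This remains true for all $B>0$, since $M(B)$ vanishes for small $B$. We may assume that $\delta\leq1/2$. M\"obius inversion then gives
\begin{equation}\label{eq:final}
\begin{split}
N_U(B)&=\frac14\sum_{d,e\geq1}\mu(d)\mu(e)M\left(\frac B{d^{k-1}e^{n-2}}\right)\\
&=\frac{\gamma B\log B}{4\zeta(k-1)\zeta(n-2)}+c_V'B+O(B^{1-\delta}).
\end{split}
\end{equation}

\subsection{The local densities}
It remains to find $\gamma$, and for this no error term is needed. Let $\mathcal Y$ be the set of primitive $\yy$ with $Y/2<\|\yy\|\leq Y$ and $\bQ(\yy)\neq\zero$. We have $g(\yy)\phi(\bQ(\yy))\ll1$. So by the last part of Lemma \ref{lem:lattice},
\begin{equation}\label{eq:shell}
Y^{2-n}\sum_{\yy\in\mathcal Y}b(\yy)=Y^{-n}\sum_{\yy\in\mathcal Y}g(\yy)\phi(\bQ(\yy/Y))+O(Y^{-1}).
\end{equation}

Fix a large integer $D$. In the last sum replace $g(\yy)$ by $(g(\yy),D!)$ and $\phi$ by $\min\{\phi,D\}$. Both original factors are $\gg1$, so this alters only terms of size $\gg D$. By Lemma \ref{lem:gcd}, it changes \eqref{eq:shell} by $O(D^{-1/9})$, uniformly in $Y$.

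The new summand is a periodic function of $\yy$ times a bounded continuous function of $\yy/Y$. Primitive vectors are equidistributed in the shell and in the primitive residue classes. As $Y\to\infty$, the truncated expression therefore tends to
$$\int_{1/2<\|\yy\|\leq1}\min\{\phi(\bQ(\yy)),D\}\intd\yy\;\prod_p\int_{\ZZ_p^n\setminus p\ZZ_p^n}\frac{\mathrm d\yy}{\max\{|D!|_p,\max_i|Q_i(\yy)|_p\}}.$$
Now let $D\to\infty$. By monotone convergence and \eqref{eq:peyre}, the limit of \eqref{eq:shell} is
$$(1-2^{2-n})\,\sigma_\infty\,\zeta(k-1)\prod_p\sigma_p.$$
This is finite, and it is positive because the $p$-adic integral is at least $1-p^{-n}$. Summing over dyadic shells, and then over the multiples of each primitive vector, we obtain
$$\gamma=\zeta(k-1)\zeta(n-2)\,\sigma_\infty\prod_p\sigma_p.$$
The leading coefficient in \eqref{eq:final} is thus the constant $c_V$ of \eqref{eq:peyre}, and Theorem \ref{thm:main} is proved. \qed

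\end{document}
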